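\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fB}{\mathfrak B}
\newcommand{\ot}{\mathbin{\widehat\otimes}}
\newcommand{\Db}{{\rm D^b_{coh}}}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\im}{im}

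\begin{document}

\title[Direct images under convex-concave maps]{Grauert's direct image theorem for convex-concave maps via universal cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Grauert's direct image theorem from proper maps to $(p,q)$-convex-concave maps $f:X\to S$ of complex analytic spaces. If a coherent sheaf $\cF$ has depth at least $r$ on the concave end, then $R^kf_*\cF$ is coherent for $p\le k<r-q-\dim S$. This is the range conjectured by Siu, and it is optimal. More generally, for complexes with coherent cohomology and over an arbitrary base, we prove coherence and a base change theorem in the whole Andreotti--Grauert range of the fibres, with or without proper supports.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper extends Grauert's direct image theorem \cite{Gr60} to holomorphic maps whose fibres have both a convex end and a concave end.

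Let $f:X\to S$ be a holomorphic map of complex analytic spaces. It is called $(p,q)$-convex-concave if there is a function $\varphi:X\to(a_*,b_*)$ such that $(f,\varphi)$ is proper, $\varphi$ is $p$-convex where its values are close to $b_*$, and $\varphi$ is $q$-convex where they are close to $a_*$ (Definition \ref{def:cc}). The latter region is the concave end.

\begin{thm}\label{thm:siu}
Let $f$ be $(p,q)$-convex-concave, with $\dim S\le n$. If $\cF$ is a coherent sheaf of depth at least $r$ on the concave end, then $R^kf_*\cF$ is coherent for
\begin{equation}\label{eq:range}
p\le k<r-q-n .
\end{equation}
\end{thm}

When both ends are empty, $f$ is proper, and coherence in all degrees is Grauert's theorem. Other proofs are due to Forster--Knorr \cite{FK71}, Kiehl--Verdier \cite{KV71} and Clausen--Scholze \cite{CS}. Shen--Yu \cite{SY25} recently gave a differential-geometric proof, stated for complexes with coherent cohomology. When $S$ is a point, Theorem \ref{thm:siu} is the finiteness theorem of Andreotti--Grauert \cite{AG62}; see also \cite{Ra73}.

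Maps with only a convex end were treated by Siegfried \cite{Sie74}, and for proper supports by Ermine \cite{Er79}. Maps with only a concave end were treated by Siu \cite{Siu70}, and in the optimal range by Ramis--Ruget \cite{RR74}. Theorem \ref{thm:siu} is the \emph{mixed case}, conjectured by Siu \cite{Siu74}. Partial results are in \cite{Siu72,Siu74}, and the range \eqref{eq:range} is known for $p=q=1$; see the summary in the introduction of \cite{Fu82}. To our knowledge, the general case has remained open.

We prove a stronger statement, Theorem \ref{thm:main}. It applies to objects of $\Db(X)$, so it contains the coherence assertion of \cite[Theorem 1.1]{SY25}. It replaces $r-n$ by the depth along the fibres, it describes base change by a complex of free modules of finite rank, and it also covers $Rf_!$.

\subsection{The universal cocycle}
In the classical proofs, shrinking $X$ gives a nuclear morphism $M_1\to M_0$ between complexes that compute $Rf_*\cF$. If it is a quasi-isomorphism in all large degrees, one concludes by descending induction \cite{FK71,KV71,Ho73}. If it is one in all small degrees, one can use duality \cite{RR74}. In the mixed case the cohomology may be infinite-dimensional on both sides of \eqref{eq:range}, and neither induction has a starting point.

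We work in a single degree $k$. The cocycles of $M_0$ that come from a given Banach space are all specialisations of one cocycle, whose coefficients lie in a Fr\'echet module $Q_0$ over the base. We show that the extension theorems of Andreotti--Grauert hold with coefficients in \emph{every} Fr\'echet module. Extending the universal cocycle then gives an extension operator for cocycles which depends holomorphically on the base point.

\subsection{Spectral truncation}
Composing this operator with the restriction, we get a holomorphic family of compact operators. It preserves cocycles and induces the identity in cohomology. Its spectral subspace near the eigenvalue $1$ has finite rank and carries the whole direct image. This step plays the role of the spectral truncation of the Laplacian in \cite{BSW23,SY25}.

\subsection{Some remarks}
Several ingredients are borrowed. A module representing cocycles is used in Grothendieck's theory of base change \cite[\S7]{EGA}. Tensor products of Fr\'echet modules are used as in \cite{KV71,RR74}, and compatible free resolutions as in \cite{FK71}. Section \ref{S:AG} adapts the bumping method of \cite{AG62} and Kashiwara's deformation argument \cite[Proposition 2.7.2]{KS90}.

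We use Cartan's Theorems A and B, on Stein spaces and on Stein compact sets, and the following standard facts \cite{GR84,De}.
\begin{enumerate}[\indent a)]
\item A subsheaf of a coherent sheaf generated by a family of global sections is coherent, and is locally generated by finitely many of them.
\item The sections of a coherent subsheaf form a closed subspace.
\item Restriction of sections to a relatively compact open subset is compact, and so factors through a Banach space.
\end{enumerate}

\subsection{Organisation of the paper}
Section \ref{S:main} contains the main result, its consequences, and the examples showing optimality. Cohomology with coefficients in a Fr\'echet module is constructed in Section \ref{S:coef}, and its behaviour at the two ends is studied in Section \ref{S:AG}. Section \ref{S:univ} gives a finiteness criterion in one degree. The main result is proved in Section \ref{S:proof}.

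Complex spaces are Hausdorff and may be non-reduced. The symbol $\ot$ denotes the completed projective tensor product over $\C$. Derived functors of unbounded complexes are understood as in \cite{Sp88}.

\section{Statement of the main result}\label{S:main}

Here we state the direct image theorem in its general form. The definitions are in Sections \ref{s:cc} and \ref{s:depth}, and the theorem is in Section \ref{s:thm}. We deduce Theorem \ref{thm:siu} in Section \ref{s:cons} and discuss optimality in Section \ref{s:sharp}.

\subsection{Convex-concave maps}\label{s:cc}
Let $p,q\ge1$. A real $C^2$ function on an open subset of $\C^N$ is \emph{$p$-convex} if its Levi form has at least $N-p+1$ positive eigenvalues at every point. A function on a complex space is $p$-convex if, near each point, it is the restriction of such a function under some local closed embedding.

\begin{defin}\label{def:cc}
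A holomorphic map $f:X\to S$ is \emph{$(p,q)$-convex-concave} if there are $-\infty\le a_*<a_\#<b_\#<b_*\le+\infty$ and a continuous function $\varphi:X\to(a_*,b_*)$ such that
\begin{enumerate}[\indent a)]
\item $(f,\varphi):X\to S\times(a_*,b_*)$ is proper;
\item $\varphi$ is $p$-convex on the convex end $X^+=\{\varphi>b_\#\}$;
\item $\varphi$ is $q$-convex on the concave end $X^-=\{\varphi<a_\#\}$.
\end{enumerate}
We put $X_a^b=\{a<\varphi<b\}$ and $K_a^b=\{a\le\varphi\le b\}$.
\end{defin}

\subsection{Depth along the fibres}\label{s:depth}
Let $G$ be a complex of $\cO_{X,x}$-modules with bounded, finitely generated cohomology. Its depth is the least $j$ with ${\rm Ext}^j(\C,G)\ne0$. Depth is unchanged by a closed embedding of $(X,x)$ in $\C^N$, and the self-duality of the Koszul complex gives
\begin{equation}\label{eq:AB}
\depth G=N+\inf\big\{j:H^j\big(G\otimes^L_{\cO_{\C^N,x}}\C\big)\ne0\big\}.
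\end{equation}

\begin{defin}
Let $\cF\in\Db(X)$ and $\rho\in\mathbf Z$. We write $\depth_f\cF\ge\rho$ at $x$ if the complex
\[
\cF(x)=\cF_x\otimes^L_{\cO_{S,f(x)}}\C
\]
has bounded cohomology and depth at least $\rho$.
\end{defin}

If $\cF$ is a sheaf flat over $S$, this is a condition on the usual depth of its restriction to the fibre. If $S$ is smooth of dimension $n$, then $\cF(x)$ is a Koszul complex on $n$ elements of the maximal ideal. It is then bounded for every $\cF$, and \eqref{eq:AB} gives
\begin{equation}\label{eq:smooth}
\depth\cF(x)=\depth\cF_x-n .
\end{equation}

\subsection{The direct image theorem}\label{s:thm}
For a coherent sheaf $\cM$ on $S$, put $\cF_\cM=\cF\otimes^L_{\cO_X}Lf^*\cM$.

\begin{thm}\label{thm:main}
Let $f:X\to S$ be $(p,q)$-convex-concave, let $\cF\in\Db(X)$, and let $c,\rho,k\in\mathbf Z$.
\begin{enumerate}[\indent 1)]
\item Assume that $\cH^j\cF=0$ on $X^+$ for $j>c$, that $\depth_f\cF\ge\rho$ on $X^-$, and that
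\[
p+c\le k<\rho-q .
\]
Then near each point of $S$ there is a complex $\cL=(\cL^{k-1}\to\cL^k\to\cL^{k+1})$ of free $\cO_S$-modules of finite rank, with isomorphisms
\begin{equation}\label{eq:bc}
R^kf_*\cF_\cM\simeq\cH^k(\cL\otimes\cM)
\end{equation}
functorial in the coherent sheaf $\cM$. In particular, $R^kf_*\cF_\cM$ is coherent. Moreover, for $a_*\le a<a_\#$ and $b_\#<b\le b_*$, the restriction
\[
R^kf_*\cF_\cM\to R^k(f_{|X_a^b})_*\cF_\cM
\]
is an isomorphism.
\item Assume that $\cH^j\cF=0$ on $X^-$ for $j>c$, that $\depth_f\cF\ge\rho$ on $X^+$, and that
\[
q+c<k\le\rho-p .
\]
Then $R^kf_!\cF_\cM$ has a local description as in \eqref{eq:bc}. In particular, it is coherent.
\end{enumerate}
\end{thm}
\begin{proof}
See Section \ref{S:proof}, which relies on Sections \ref{S:coef}--\ref{S:univ}.
\end{proof}

For a proper map we can take $\varphi$ constant and both ends empty. Then $c$ and $\rho$ are arbitrary, and all degrees are covered.

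\subsection{Some consequences}\label{s:cons}

\begin{cor}\label{cor:siu}
Suppose $\dim S\le n$. In Theorem \ref{thm:main}, replace the condition $\depth_f\cF\ge\rho$ by $\depth\cF_x\ge\rho+n$ on the same end. Then the assertions on coherence and on restriction hold for $\cM=\cO_S$. In particular, Theorem \ref{thm:siu} holds.
\end{cor}
\begin{proof}
After shrinking $S$, there is a finite map $g$ from $S$ to a manifold of dimension at most $n$. The map $gf$ is $(p,q)$-convex-concave. By \eqref{eq:smooth}, Theorem \ref{thm:main} applies to it. The functor $g_*=g_!$ is exact and faithful. It therefore suffices to show that an $\cO_S$-module $\mathcal G$ is coherent when $g_*\mathcal G$ is coherent.

Local generators of $g_*\mathcal G$ give a surjection $\cO_S^l\to\mathcal G$. Its kernel again has coherent direct image, so it is locally finitely generated. Thus $\mathcal G$ is coherent.
\end{proof}

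\begin{cor}\label{cor:semi}
Let $f$ be $(p,q)$-convex-concave. Let $\cF$ be a coherent sheaf, flat over $S$, whose restrictions $\cF_s$ to the fibres $X_s$ have depth at least $\rho$ on $X^-$. For $p\le k<\rho-q$, the number $h^k(s)=\dim H^k(X_s,\cF_s)$ is finite, and the sets $\{h^k\ge l\}$ are analytic. If $S$ is reduced and $h^k$ is constant, then $R^kf_*\cF$ is locally free with fibres $H^k(X_s,\cF_s)$.
\end{cor}
\begin{proof}
Take for $\cM$ the residue field at $s$. By \eqref{eq:bc}, $h^k(s)$ is the rank of $\cL^k$ minus the ranks at $s$ of the two differentials of $\cL$. This gives the first assertion. If $h^k$ is constant, both ranks are locally constant. Over a reduced base, the images and kernels of the differentials are then subbundles.
\end{proof}

\subsection{Optimality}\label{s:sharp}

\begin{exa}
None of the four bounds on $k$ in Theorem \ref{thm:main} can be improved, and neither can those in \eqref{eq:range}.

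Let $N>p+q$. Write the points of $\mathbf P^N$ as $[z:w]$, with $z\in\C^l$ and $w\in\C^{N+1-l}$, and put $v=|w|^2/|z|^2$. The functions $v$ and $v+\log v$ are strictly plurisubharmonic in $w$, hence $l$-convex, where they are defined. Set
\begin{align*}
Y_1&=\{z\ne0\}, &\varphi_1&=v, &&\text{with }l=p,\\
Y_2&=\{w\ne0\}, &\varphi_2&=\min(v+\log v,0), &&\text{with }l=q.
\end{align*}
Let $Y=Y_1\sqcup Y_2$, and let $S$ be the unit ball of $\C^n$. With the function $\varphi_i+|s|^2$, the projection $f:Y\times S\to S$ is $(p,q)$-convex-concave. A line bundle on $Y\times S$ has $c=0$, $\rho=N$ and $r=N+n$.

Compute $H^{p-1}(Y_1,\cO)$ with the cover $\{z_i\ne0\}$. The Laurent monomials of degree $0$ with negative exponents in all the $z_i$ give infinitely many independent classes. They are detected by continuous linear forms, namely the Laurent coefficients. The same holds for $H^{N-q}(Y_2,\cO)$. Restriction to the fibre maps $(R^kf_*\cO)_s\otimes_{\cO_{S,s}}\C$ onto $H^k(Y,\cO)$. So $R^kf_*\cO$ is not coherent for $k=p-1$ or $k=\rho-q$.

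By Serre duality, the same linear forms show that $H_c^k(Y,\Omega_Y^N)$ has infinite dimension for $k=\rho-p+1$ and $k=q$. In these degrees, $R^kf_!$ of the pull-back of $\Omega_Y^N$ is not coherent.
\end{exa}

\section{Cohomology with coefficients in a Fr\'echet module}\label{S:coef}

In this section we replace the coherent sheaf $\cM$ in $\cF_\cM$ by an arbitrary Fr\'echet module. After recalling tensor products in Section \ref{s:tens}, we give the definition in Section \ref{s:FQ}. We then construct a global model in Section \ref{s:cech} and a local one in Section \ref{s:loc}.

Theorem \ref{thm:main} is local on $S$. From now on, $S$ is a closed subspace of a polydisc. We shrink it so that the structure sheaf of the diagonal of $S\times S$ has a resolution, possibly infinite, by free modules of finite rank. Let $B$ be a relatively compact concentric polydisc, and put
\[
V=S\cap B,\qquad \overline V=S\cap\overline B,\qquad A=\cO_S(V),\qquad X_{\overline V}=f^{-1}(\overline V).
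\]
Then $X$ is second countable, and $\varphi:X_{\overline V}\to(a_*,b_*)$ is proper. It is enough to prove the theorem over $V$.

\subsection{Tensor products}\label{s:tens}
Let $F,F'$ be nuclear Fr\'echet spaces, $Q$ a Fr\'echet space, and $E$ a Banach space. We use the following facts; see \cite{Gro55} and \cite[Section IX.5]{De}.
\begin{enumerate}[\indent a)]
\item On Fr\'echet spaces, the functor $\ot Q$ preserves surjections, maps with dense image, and countable products.
\item If $F\to F'$ has kernel $Z$, then $F\ot Q\to F'\ot Q$ has kernel $Z\ot Q$. Hence a complex of nuclear Fr\'echet spaces that is exact in some degree stays exact in that degree after applying $\ot Q$.
\item An element of $F\ot Q$ killed by $\lambda\otimes1$ for all $\lambda\in F^*$ is zero. The space $F\ot E^*$ is the space of continuous linear maps $E\to F$. If $c_0(Q)$ denotes the space of null sequences in $Q$, then $F\ot c_0(Q)=c_0(F\ot Q)$.
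\item The sections of a coherent sheaf form a nuclear Fr\'echet space. For Stein open sets $U\subset X$ and $V'\subset S$, we have $\cO(U)\ot\cM(V')=\Gamma(U\times V',{\rm pr}_2^*\cM)$.
\end{enumerate}

Apply b) to \v Cech complexes. We find that $U\mapsto\cO(U)\ot Q$ is a sheaf $\cO_X(Q)$, acyclic on Stein open sets. Applying b) to free resolutions of coherent sheaves shows that $\cO_X(Q)$ is flat over $\cO_X$. On an open subset of $\C^N$, its cohomology is computed by the Dolbeault complex tensored with $Q$.

By a \emph{module} $Q$ we shall mean a Fr\'echet space with a continuous action of $A$. A \emph{nuclear complex} is a graded space $M$ whose components are nuclear Fr\'echet spaces, together with a continuous $A$-linear differential on $M\ot A$. It induces a differential $d$ on $M\ot Q$ for every module $Q$.

\begin{prop}\label{prop:trans}
If $M$ is bounded above and $M\ot A$ is exact, then $M\ot Q$ is exact for every module $Q$.
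\end{prop}
\begin{proof}
Consider the bar double complex $(M^j\ot A)\ot A^{\ot l}\ot Q$, $l\ge0$. It has finitely many terms in each total degree. For fixed $l$ it is exact, by b). For fixed $j$ it resolves $M^j\ot Q$, by the usual contracting homotopy.
\end{proof}

\subsection{The complex $\cF_Q$}\label{s:FQ}
Let $\gamma:X\to X\times S$ be the graph of $f$. Let $\cP$ be the pull-back by $f\times1$ of the resolution of the diagonal. The diagonal and $S\times S$ are flat over the first factor, so $\cP$ resolves $\gamma_*\cO_X$. By the projection formula,
\begin{equation}\label{eq:graph}
{\rm pr}_1^*\cF\otimes\cP\otimes{\rm pr}_2^*\cM\simeq\gamma_*\cF_\cM .
\end{equation}
The tensor products on the left need not be derived, because ${\rm pr}_2^*\cM$ is flat over $X$.

Let $Q$ be a module. The algebra $\cO(U\times V)=\cO(U)\ot A$ acts on $\cO(U)\ot Q$. So the matrices of $\cP$ define a bounded above complex $\cK_Q$ on $X$, whose terms are finite sums of copies of $\cO_X(Q)$.

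\begin{defin}
Put $\cF_Q=\cF\otimes_{\cO_X}\cK_Q$. For open sets $\Omega'\subset\Omega\subset X$, let $H^k(\Omega,\Omega';Q)$ be the hypercohomology of $\cF_Q$ on $\Omega$ with supports in $\Omega\setminus\Omega'$. We omit $\Omega'$ when it is empty.
\end{defin}

If $U$ is Stein and disjoint from $X_{\overline V}$, then $\cP$ is exact on $U\times V$, hence contractible by Theorem B. Thus $\cF_Q$ is acyclic outside $X_{\overline V}$. In particular, $H^k(\Omega,\Omega';Q)$ depends only on the traces of $\Omega$ and $\Omega'$ on $X_{\overline V}$.

\subsection{\v Cech complexes}\label{s:cech}
Represent $\cF$ by a bounded below complex of injective $\cO_X$-modules. Choose countably many Stein compact sets $W_i$ whose interiors cover $X$. For a finite non-empty set $I$ of indices, put $W_I=\bigcap_{i\in I}W_i$.

\begin{prop}\label{prop:sys}
There are bounded above complexes $\cE_I$ of free $\cO_{X|W_I}$-modules of finite rank, and quasi-isomorphisms $\cE_I\to\cF_{|W_I}$. They can be equipped with transitive morphisms $\cE_{J|W_I}\to\cE_I$, $J\subset I$, which commute with the maps to $\cF$.
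\end{prop}
\begin{proof}
By induction on $|I|$, we construct $\cE_I=\bigoplus_{\emptyset\ne J\subset I}\mathcal G_{J|W_I}$, where $\mathcal G_J$ is graded free and $d\mathcal G_J\subset\cE_J$. The summands with $J\ne I$ form a complex mapping to $\cF_{|W_I}$. The cohomology of the cone of this map is coherent and bounded above.

The terms and the cohomology sheaves of the cone are acyclic on $W_I$, which has finite cohomological dimension. So every section of a cohomology sheaf is represented by a cocycle on $W_I$. By Theorem A, we can kill the top cohomology sheaf by adding finitely many free generators. Repeating this in descending degrees produces $\mathcal G_I$.
\end{proof}

A \emph{labelled family} $\fU$ is a countable family of Stein open sets $U_\alpha$, each with an index $i(\alpha)$ such that $U_\alpha\subset W_{i(\alpha)}$. We denote its union by $|\fU|$. Refinement maps are required to preserve labels. Consider the alternating \v Cech cochains
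\begin{equation}\label{eq:cech}
\prod_{\alpha_0<\dots<\alpha_j}\Gamma\big(U_{\alpha_0}\cap\dots\cap U_{\alpha_j},\ \cE_{\{i(\alpha_0),\dots,i(\alpha_j)\}}\otimes\cK_Q\big),
\end{equation}
and form the total complex using products. The result is $M(\fU)\ot Q$, for a nuclear complex $M(\fU)$ independent of $Q$. For a subfamily $\fU'$, let $M(\fU,\fU')$ be the kernel of the projection $M(\fU)\to M(\fU')$. This projection splits in each degree.

\begin{prop}\label{prop:cech}
Let $\Omega=|\fU|$ and $\Omega'=|\fU'|$. There are isomorphisms
\[
H^k(M(\fU,\fU')\ot Q)\simeq H^k(\Omega,\Omega';Q),
\]
natural in $Q$ and compatible with refinements. If $V'\subset V$ is a Stein open set and $Q=\cM(V')$, these groups are naturally isomorphic to
\[
H^k(\Omega\cap f^{-1}V',\Omega'\cap f^{-1}V';\cF_\cM).
\]
\end{prop}
\begin{proof}
Let $\cF_Q\to\mathcal J$ be a K-injective resolution. Each intersection $U$ in \eqref{eq:cech} is Stein and has finite cohomological dimension. The terms of $\cK_Q$ are flat, and acyclic on $U$. Hence $\Gamma(U,\cE_I\otimes\cK_Q)\to\Gamma(U,\mathcal J)$ is a quasi-isomorphism.

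It follows that $M(\fU)\ot Q$ is quasi-isomorphic to the product total \v Cech complex of $\mathcal J$, which computes $R\Gamma(\Omega,\cF_Q)$. Taking cones gives the statement for pairs. For the last assertion, apply the same argument to the sets $U_\alpha\times V'$, using d) and \eqref{eq:graph}.
\end{proof}

Fix a labelled family $\fB$ which is a basis of the topology of $X$. Let $\fB(\Omega)$ consist of its members that are relatively compact in $\Omega$. We give $H^k(\Omega,\Omega';Q)$ the quotient topology from the cocycles of $M(\fB(\Omega),\fB(\Omega'))\ot Q$. It need not be Hausdorff.

Restriction maps and the connecting maps of a triple come from continuous maps of cocycles. So they are continuous. By the open mapping theorem, \emph{they are open whenever they are surjective}. In particular, excision isomorphisms are homeomorphisms.

\begin{prop}\label{prop:nat}
Let $F$ be a nuclear Fr\'echet space. Linear maps $\chi_Q:F\ot Q\to H^k(\Omega,\Omega';Q)$ that are natural in $Q$ are continuous.
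\end{prop}
\begin{proof}
A null sequence $(x_l)$ in $F\ot Q$ is an element of $F\ot c_0(Q)$. Represent its image under $\chi_{c_0(Q)}$ by a cocycle. By c), this is a null sequence of cocycles with coefficients in $Q$. By naturality, its $l$-th term represents $\chi_Q(x_l)$.
\end{proof}

\subsection{A local model}\label{s:loc}
Let $i$ be a closed embedding of a neighbourhood $U$ of $x\in X$ into an open subset of $\C^N$. Let $D\subset\C^N$ be a sufficiently small ball centred at $x$. As above, a complex $\Lambda$ of free $\cO_{D\times V}$-modules of finite rank defines a complex $\Lambda_Q$ on $D$, whose terms are finite sums of copies of $\cO_D(Q)$.

\begin{prop}\label{prop:loc}
There is a bounded above complex $\Lambda$ of this kind with quasi-isomorphisms $\Lambda_Q\to i_*\cF_Q$ on $D$, natural in $Q$. It can be chosen with the following properties.
\begin{enumerate}[\indent a)]
\item If $\cH^j\cF=0$ on $U$ for $j>c$, then $\Lambda^j=0$ for $j>c$.
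\item If $\depth_f\cF\ge\rho$ on $U$, then $\Lambda$ is the direct sum of a contractible complex and a complex concentrated in degrees $\ge\rho-N$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume $U\subset W_l$ for some $l$. The complex
\[
\mathcal R=(i\times1)_*({\rm pr}_1^*\cE_{\{l\}}\otimes\cP)
\]
is bounded above, has coherent terms, and represents $(i,f)_*\cF$. Choose a free resolution $\Lambda\to\mathcal R$ over the Stein compact set $\overline D\times\overline V$. We can arrange that a) holds.

For a Stein open set $G\subset D$, the map $\Lambda(G\times V)\to\mathcal R(G\times V)$ is a quasi-isomorphism, by Theorem B. The terms of its cone are finite sums of copies of $\cO(G)\ot A$ and $\cO_X(G\cap U)\ot A$. By Proposition \ref{prop:trans}, $\Lambda_Q\to i_*(\cE_{\{l\}}\otimes\cK_Q)$ is a quasi-isomorphism.

The fibre of $\Lambda$ at a point outside the graph is exact. At a point $(y,f(y))$ of the graph, it represents $\cF(y)\otimes^L_{\cO_{D,y}}\C$. Under the assumption of b), all fibres are thus exact in degrees $<\rho-N$, by \eqref{eq:AB}. So $\Lambda$ is exact in these degrees, and the cokernel of $\Lambda^{j-1}\to\Lambda^j$ is locally free for $j\le\rho-N$. The resulting short exact sequences of vector bundles split on the Stein space $D\times V$. This gives b).
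\end{proof}

\section{Andreotti--Grauert theory with coefficients}\label{S:AG}

We now determine how the cohomology of $\cF_Q$ changes across the level sets of $\varphi$. Section \ref{s:CN} deals with the structure sheaf of $\C^N$. Superlevel sets are treated in Section \ref{s:sup}, and sublevel sets in Section \ref{s:sub}.

\subsection{Open subsets of $\C^N$}\label{s:CN}
For a complex manifold $Y$, let $Z^j(Y)$ be the Fr\'echet space of smooth $\overline\partial$-closed $(0,j)$-forms. We need the vanishing and approximation theorems of Andreotti--Grauert \cite{AG62} in the following form; see also \cite[Chapter IX]{De}.

\begin{thm}\label{thm:AG}
Let $\Psi$ be a smooth $p$-convex exhaustion function on a complex manifold $Y$. Then $H^j(Y,\cO)=0$ for $j\ge p$. For every $t$, the restriction $Z^{p-1}(Y)\to Z^{p-1}(\{\Psi<t\})$ has dense image.
\end{thm}

\begin{cor}\label{cor:ball}
Let $\psi$ be $p$-convex on a ball $D\subset\C^N$, and let $G=\{\psi<t\}$. Then $H^j(G,\cO)=0$ for $j\ge p$, and $Z^{p-1}(\C^N)\to Z^{p-1}(G)$ has dense image.
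\end{cor}
\begin{proof}
Let $\eta\ge0$ be a smooth plurisubharmonic exhaustion of $D$. Then $\eta+(t-\psi)^{-1}$ is a $p$-convex exhaustion of $G$. For $\epsilon>0$, the function $e^\psi+\epsilon\eta$ is a $p$-convex exhaustion of $D$. Its sublevel set $\{e^\psi+\epsilon\eta<e^t-\epsilon\}$ is relatively compact in $G$, and contains any given compact subset of $G$ when $\epsilon$ is small.

These properties persist after a fine $C^2$ approximation by smooth functions. Theorem \ref{thm:AG} now gives the vanishing, and the density of $Z^{p-1}(D)$ in $Z^{p-1}(G)$. It also shows that $Z^{p-1}(\C^N)$ is dense in $Z^{p-1}(D)$.
\end{proof}

\begin{prop}\label{prop:stalk}
If $\psi$ is $q$-convex near $y\in\C^N$ and $t=\psi(y)$, then
\[
\cH^j_{\{\psi\le t\}}(\cO(Q))_y=0\qquad\text{for }j\le N-q .
\]
\end{prop}
\begin{proof}
Put $m=N-q+1$, and first take coefficients in $\cO$. Let $G$ be as in Corollary \ref{cor:ball}, with $q$ in place of $p$. For $j\le m$, the operator $\overline\partial$ on $(N,N-j)$-forms on $G$ has closed range. By Hahn--Banach, a compactly supported $(0,j)$-current is then $\overline\partial$-exact with compact support in $G$ if and only if it annihilates the closed $(N,N-j)$-forms. So Corollary \ref{cor:ball} shows that $H^j_c(G)=0$ for $j<m$, and that $H_c^m(G)\to H_c^m(\C^N)$ is injective.

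Let $K=\overline D\cap\{\psi'\le t\}$, where $\psi'$ is $q$-convex near a closed ball $\overline D$. Then $K$ is the intersection of sets $G_l$ of the above type, with $G_{l+1}\Subset G_l$. The systems $R\Gamma_c(G_l)$ and $R\Gamma_{\overline{G_l}}$ interlace, so we have the Milnor sequence
\[
0\to{\varprojlim}^1H_c^{j-1}(G_l)\to H^j_K\to\varprojlim H_c^j(G_l)\to0 .
\]
Hence $H_K^j=0$ for $j<m$, and $H_K^m\to H_c^m(\C^N)$ is injective.

Now let $D$ be a small ball centred at $y$. Choose $\theta\in C_c^\infty(D)$ with $\theta\ge0$ and $\theta(y)>0$, so small that $\psi+\theta$ is $q$-convex. Let $K\supset K'$ be the compact sets defined by $\psi$ and $\psi+\theta$. By the above, $H^m_{K'}\to H^m_K$ is injective, and therefore $H^j_{K\setminus K'}=0$ for $j<m$.

These groups are computed by the cone of the restriction between the Dolbeault complexes of $\C^N\setminus K'$ and $\C^N\setminus K$. By Section \ref{s:tens}, they also vanish with coefficients in $\cO(Q)$. As $D$ shrinks, the sets $K\setminus K'$ form a basis of open neighbourhoods of $y$ in $\{\psi\le t\}$. This proves the proposition.
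\end{proof}

\subsection{Superlevel sets}\label{s:sup}
In the next two propositions, $J\subset(a_*,b_*)$ is an open interval and $Q$ is any module.

\begin{prop}\label{prop:concave}
Assume that on $\varphi^{-1}(J)$ the function $\varphi$ is $q$-convex and $\depth_f\cF\ge\rho$. If $t\in J$ and $\inf J\le t'<t$, then
\[
H^j(\{\varphi>t'\},\{\varphi>t\};Q)=0\qquad\text{for }j\le\rho-q .
\]
\end{prop}
\begin{proof}
By Proposition \ref{prop:loc} b), the cohomology of $\cF_Q$ is bounded below over compact subintervals of $J$. Let $u\in J$. By Propositions \ref{prop:loc} b) and \ref{prop:stalk}, the stalks of $R\Gamma_{\{\varphi\le u\}}\cF_Q$ on $\{\varphi=u\}$ have no cohomology in degrees $\le(\rho-N)+(N-q)$. Since $\varphi$ is proper on $X_{\overline V}$, for $j\le\rho-q$ we get
\begin{equation}\label{eq:germ}
\varinjlim_{u'\uparrow u}H^j(\{\varphi>u'\},\{\varphi>u\};Q)
=H^j\big(X_{\overline V}\cap\{\varphi=u\},R\Gamma_{\{\varphi\le u\}}\cF_Q\big)=0 .
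\end{equation}

Assume first $t'\in J$. For $u\in[t',t]$, put $H^j_u=H^j(\{\varphi>u\},\{\varphi>t\};Q)$. We show by induction on $j\le\rho-q$ that all the $H_u^j$ vanish. This is clear for $j\ll0$.

Let $\xi\in H^j_{t'}$, and let $u_0$ be the infimum of those $u$ for which $\xi$ vanishes in $H^j_u$. Note that $H_t^j=0$. If $u_0<t$, the induction hypothesis and the Milnor sequence give $H^j_{u_0}=\varprojlim_{u>u_0}H^j_u$. So in all cases $\xi$ vanishes in $H^j_{u_0}$. If $u_0>t'$, then \eqref{eq:germ} and the exact sequence of a triple show that $\xi$ vanishes for some $u<u_0$, a contradiction. Thus $\xi=0$. The same argument applies with any $u\in[t',t]$ in place of $t'$, which completes the induction.

The case $t'=\inf J$ follows by one more use of the Milnor sequence.
\end{proof}

\subsection{Sublevel sets}\label{s:sub}

\begin{prop}\label{prop:convex}
Assume that on $\varphi^{-1}(J)$ the function $\varphi$ is $p$-convex and $\cH^j\cF=0$ for $j>c$. For $t<t'$ in $J$, the group
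\[
H^j(\{\varphi<t'\},\{\varphi<t\};Q)
\]
vanishes if $j>p+c$, and $\{0\}$ is dense in it if $j=p+c$.
\end{prop}
\begin{proof}
Put $h=p+c$. Call a pair of open sets \emph{good} if its cohomology has the two stated properties.

\underline{Step 1: transitivity.}
If $(\Omega_2,\Omega_1)$ and $(\Omega_1,\Omega_0)$ are good, so is $(\Omega_2,\Omega_0)$. The vanishing is clear. In the exact sequence
\[
H^h(\Omega_2,\Omega_1;Q)\to H^h(\Omega_2,\Omega_0;Q)\to H^h(\Omega_1,\Omega_0;Q)\to0,
\]
the second map is open, so its kernel is dense. The first map is continuous, so this kernel lies in the closure of $\{0\}$.

\underline{Step 2: bumps.}
Fix a compact interval $J_0\subset J$. Cover $X_{\overline V}\cap\varphi^{-1}(J_0)$ by open sets $U_1,\dots,U_l\subset\varphi^{-1}(J)$. We take $U_\nu$ closed in a ball $D_\nu$ as in Proposition \ref{prop:loc}, such that $\varphi$ has a $p$-convex extension near $\overline{D_\nu}$.

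Choose squares $\theta_\nu$ of smooth functions with compact support in $U_\nu$, such that $\sum\theta_\nu\le1$, with equality on $X_{\overline V}\cap\varphi^{-1}(J_0)$. They have smooth non-negative extensions in every chart. There is $\epsilon_0>0$ such that, for $0\le\epsilon\le\epsilon_0$, the extensions of all the functions
\[
\varphi_\nu=\varphi-\epsilon(\theta_1+\dots+\theta_\nu),\qquad 0\le\nu\le l,
\]
are $p$-convex on all the balls.

By Step 1, we may assume $t,t'\in J_0$ and $\epsilon=t'-t\le\epsilon_0$. Put $\Omega_\nu=\{\varphi_\nu<t\}$. Then $\Omega_0=\{\varphi<t\}$, while $\Omega_l\subset\{\varphi<t'\}$ with equality on $X_{\overline V}$. It remains to show that each pair $(\Omega_\nu,\Omega_{\nu-1})$ is good.

\underline{Step 3: one bump.}
Let $G\subset G'\subset D_\nu$ be the open sets where the extensions of $\varphi_{\nu-1}$ and $\varphi_\nu$ are less than $t$. By excision and Proposition \ref{prop:loc} a),
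\[
H^j(\Omega_\nu,\Omega_{\nu-1};Q)\simeq H^j(G',G;\Lambda_Q),
\]
with $\Lambda$ concentrated in degrees $\le c$. By Corollary \ref{cor:ball} and Section \ref{s:tens}, $H^j(G',G;\cO(Q))$ vanishes for $j>p$. For $j=p$ it is a quotient of $Z^{p-1}(G)\ot Q$.

Since $D_\nu$ has finite cohomological dimension, the hypercohomology spectral sequence converges. It gives the vanishing for $j>h$, and a surjection
\[
\chi_Q:Z^{p-1}(G)^{{\rm rk}\,\Lambda^c}\ot Q\to H^h(\Omega_\nu,\Omega_{\nu-1};Q).
\]
This map is natural in $Q$, hence continuous by Proposition \ref{prop:nat}. It kills the forms that extend to closed forms on $\C^N$. These are dense, by Corollary \ref{cor:ball}. So $\{0\}$ is dense in the target.
\end{proof}

\section{Universal cocycle and spectral truncation}\label{S:univ}

This section proves a finiteness criterion that involves a single degree. It is stated in Section \ref{s:crit}. We construct the extension operator in Section \ref{s:ext}, truncate it in Section \ref{s:riesz}, and conclude in Section \ref{s:critproof}.

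\subsection{A finiteness criterion}\label{s:crit}
For a Fr\'echet space $F$ and a coherent sheaf $\cM$ on $V$, let $F\ot\cM$ be the sheaf $V'\mapsto F\ot\cM(V')$. Let $\mu:M_1\to M_0$ be a morphism of nuclear complexes, given by continuous linear maps $\mu^j:M_1^j\to M_0^j$.

\begin{thm}\label{thm:crit}
Assume that $\mu^k$ factors through a Banach space, and that
\begin{equation}\label{eq:mu}
H^k(M_1\ot Q)\to H^k(M_0\ot Q)
\end{equation}
is surjective for every module $Q$.
\begin{enumerate}[\indent a)]
\item Near each point of $V$ there is a complex $\cL=(\cL^{k-1}\to\cL^k\to\cL^{k+1})$ of free modules of finite rank such that the map induced by $\mu$ factors as
\[
\cH^k(M_1\ot\cM)\to\cH^k(\cL\otimes\cM)\to\cH^k(M_0\ot\cM).
\]
The factorisation is functorial in $\cM$, and its first arrow is surjective.
\item If $Q=\cM(V')$, where $V'\Subset V$ is a Stein open set, then \eqref{eq:mu} vanishes on the closure of $\{0\}$.
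\end{enumerate}
\end{thm}
\begin{proof}
The proof occupies Sections \ref{s:ext}--\ref{s:critproof}.
\end{proof}

\subsection{The extension operator}\label{s:ext}
Write $\mu^k=\iota\kappa$, where $E$ is a Banach space and $\kappa:M_1^k\to E$, $\iota:E\to M_0^k$ are continuous. For a module $Q$, an element $z\in E\ot Q$ defines a morphism of modules
\[
\widehat z:E^*\ot A\to Q,\qquad\widehat z(\xi\otimes g)=g\cdot(\xi\otimes1)z .
\]
For $e\in M_1^k\ot E^*\ot A$, put $ez=(1\otimes\widehat z)e\in M_1^k\ot Q$.

\begin{prop}\label{prop:ext}
There is an element $e$ such that, for every module $Q$ and every $z\in E\ot Q$ with $d\iota z=0$,
\begin{equation}\label{eq:ext}
d\,ez=0,\qquad \iota z-\mu\,ez\in d(M_0^{k-1}\ot Q).
\end{equation}
\end{prop}
\begin{proof}
Since $M_0^k$ is nuclear, $\iota\in M_0^k\ot E^*$. Consider $\omega=\iota\otimes1$ as a cochain of $M_0$ with coefficients in the module $E^*\ot A$. Then $(1\otimes\widehat z)\omega=\iota z$.

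Let $Q_0$ be the quotient of $E^*\ot A$ by the closed submodule generated by the elements
\begin{equation}\label{eq:rel}
(\lambda\otimes1)\,d\omega,\qquad\lambda\in(M_0^{k+1})^* .
\end{equation}
By Section \ref{s:tens} c), the image $\omega_0$ of $\omega$ in $M_0^k\ot Q_0$ is a cocycle. This is the universal cocycle. The surjectivity of \eqref{eq:mu} for $Q_0$ gives
\begin{equation}\label{eq:univ}
\omega_0=\mu e_0+dh_0,\qquad de_0=0,
\end{equation}
with $e_0\in M_1^k\ot Q_0$ and $h_0\in M_0^{k-1}\ot Q_0$. Lift $e_0$ to $e\in M_1^k\ot E^*\ot A$.

If $d\iota z=0$, then $\widehat z$ kills the elements \eqref{eq:rel}. So it factors through $Q_0$. Applying $1\otimes\widehat z$ to \eqref{eq:univ}, we obtain \eqref{eq:ext}.
\end{proof}

Put
\[
T=\kappa e\in E\ot E^*\ot A,\qquad
\cZ=\ker\big(d\iota:E\ot\cM\to M_0^{k+1}\ot\cM\big).
\]
The map $\kappa$ sends cocycles to $\cZ$, and $e$ sends $\cZ$ to cocycles. So $T$ preserves $\cZ$. By \eqref{eq:ext}, for every open set $V'\subset V$,
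\begin{equation}\label{eq:hom}
\iota(1-T)\cZ(V')\subset d\big(M_0^{k-1}\ot\cM(V')\big).
\end{equation}

\subsection{Spectral truncation}\label{s:riesz}
Lift $T$ to $E\ot E^*\ot\cO(B)$. This gives a holomorphic family of compact operators on $E$, parametrised by $B$, which we still denote by $T$.

Fix $s\in V$. Cover the spectrum of $T(s)$ by the interiors of finitely many disjoint closed discs. We require that one of them, $\delta$, is centred at $1$ and does not contain $0$. The same interiors cover the spectrum of $T(s')$ for $s'$ near $s$.

Let $g$ be holomorphic near the union of the discs. By Runge's theorem, the holomorphic family $g(T)$ is, near $s$, a locally uniform limit of polynomials in $T$. The sections of $\cZ$ form closed subspaces, so $g(T)$ preserves $\cZ$.

Apply this to the functions $1_\delta$, $1_\delta(\zeta)/\zeta$ and $(1-1_\delta(\zeta))/(1-\zeta)$. With $\Pi=1_\delta(T)$, we get a $T$-invariant decomposition
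\begin{equation}\label{eq:dec}
\cZ=\cZ'\oplus\cZ'',\qquad\cZ'=\Pi\cZ,\qquad\cZ''=(1-\Pi)\cZ,
\end{equation}
where $T$ is invertible on $\cZ'$ and $1-T$ is invertible on $\cZ''$.

The projections $\Pi(s')$ have finite rank, and near $s$ they are holomorphically conjugate to $\Pi(s)$. Hence, on a neighbourhood $V_s\subset V$ of $s$,
\[
\Pi(E\ot\cM)=\cL^k\otimes\cM,
\]
where $\cL^k$ is free of finite rank. Neither $V_s$ nor $\cL^k$ depends on $\cM$.

\begin{prop}\label{prop:L}
After shrinking $V_s$, there is a complex $\cL^{k-1}\xrightarrow{\alpha}\cL^k\xrightarrow{\beta}\cL^{k+1}$ of free modules of finite rank such that, for every $\cM$,
\[
\cZ'=\ker(\beta\otimes1_\cM),\qquad
\Pi\kappa d(M_1^{k-1}\ot\cM)=\im(\alpha\otimes1_\cM).
\]
The map $\alpha$ is given by finitely many sections $\Pi\kappa d(y\otimes1)$, with $y\in M_1^{k-1}$.
\end{prop}
\begin{proof}
The linear forms $(\lambda\otimes1)d\iota$, $\lambda\in(M_0^{k+1})^*$, generate a subsheaf of the dual of $\cL^k$. Near $s$, finitely many of them generate it. Let these be the components of $\beta$. The first equality follows from Section \ref{s:tens} c).

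Likewise, the sections $\Pi\kappa d(y\otimes1)$, $y\in M_1^{k-1}$, generate a subsheaf of $\cL^k$. Finitely many of them generate it near $s$, and these define $\alpha$. They lie in $\cZ'$ for $\cM=\cO$, so $\beta\alpha=0$.

The map $\Pi\kappa d$ sends the algebraic tensor product $M_1^{k-1}\otimes\cM(V')$ into the sections of the coherent subsheaf $\im(\alpha\otimes1_\cM)$. These sections form a closed subspace, so the same holds for the completed tensor product. The reverse inclusion is clear.
\end{proof}

\subsection{Proof of Theorem \ref{thm:crit}}\label{s:critproof}
We first prove a). By Proposition \ref{prop:L}, $\Pi\kappa$ induces a map $\cH^k(M_1\ot\cM)\to\cH^k(\cL\otimes\cM)$. It is surjective, because every germ of $\cZ'$ has the form $Tz=\Pi\kappa\,ez$ with $z\in\cZ'$, and $ez$ is a cocycle.

By \eqref{eq:hom} and \eqref{eq:dec}, $\iota$ sends $\cZ''$ to coboundaries. So for every cocycle $z$ of $M_1\ot\cM$, the germs $\iota\Pi\kappa z$ and $\mu z$ are cohomologous. It follows that $\iota$ induces a map $\cH^k(\cL\otimes\cM)\to\cH^k(M_0\ot\cM)$, and that the composite of the two maps is induced by $\mu$.

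We now prove b). Cover the closure of $V'$ by finitely many sets $V_s$. Let $y_1,\dots,y_l\in M_1^{k-1}$ be all the elements used to define the corresponding maps $\alpha$. On $V'$, consider
\[
\Phi:\cZ\oplus\cM^l\to\cZ,\qquad
\Phi(w,m)=(1-T)w+\sum_i\kappa d(y_i\otimes m_i).
\]
On $V'\cap V_s$, the operator $1-T$ is invertible on $\cZ''$. So $\ker\Phi$ is isomorphic to the kernel of $\Pi\Phi:\cZ'\oplus\cM^l\to\cZ'$, and is therefore coherent. Moreover, $\im\Phi$ contains $\cZ''\oplus\im(\alpha\otimes1_\cM)$.

Let $z\in M_1^k\ot\cM(V')$ be a limit of coboundaries. By Proposition \ref{prop:L} and closedness, $\Pi\kappa z$ is a section of $\im(\alpha\otimes1_\cM)$ on each $V'\cap V_s$. Thus $\kappa z$ is a section of $\im\Phi$ on $V'$. Since $H^1(V',\ker\Phi)=0$, we can write $\kappa z=\Phi(w,m)$ on the whole of $V'$. Then
\[
\mu z=\iota(1-T)w+d\mu\sum_iy_i\otimes m_i
\]
is a coboundary, by \eqref{eq:hom}. \qed

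\section{Proof of Theorem \ref{thm:main}}\label{S:proof}

We now combine the preceding sections. In Section \ref{s:shrink} we represent restriction maps by morphisms that factor through Banach spaces. In Section \ref{s:finite} we treat the sets $X_a^b$ and $K_a^b$. In Section \ref{s:limit} we let them exhaust $X$.

\subsection{Shrinking a pair}\label{s:shrink}

\begin{prop}\label{prop:shrink}
Let $(\Omega_0,\Omega_0')\subset(\Omega_1,\Omega_1')$ be pairs of open sets such that
\[
\Omega_0\cap X_{\overline V}\Subset\Omega_1,\qquad\Omega_0'\cap X_{\overline V}\Subset\Omega_1' .
\]
Put $M_1=M(\fB(\Omega_1),\fB(\Omega_1'))$. There is a morphism of nuclear complexes $\mu:M_1\to M_0$ which induces the restriction $H^k(\Omega_1,\Omega_1';Q)\to H^k(\Omega_0,\Omega_0';Q)$ for all $Q$, and which factors in each degree through a Banach space.
\end{prop}
\begin{proof}
Choose finitely many $U^1_\alpha\in\fB(\Omega_1)$, and Stein open sets $U_\alpha^0\Subset U^1_\alpha$ with the same labels, such that the $U_\alpha^0$ cover $\Omega_0\cap X_{\overline V}$. We also require that those with $U_\alpha^1\in\fB(\Omega_1')$ cover $\Omega_0'\cap X_{\overline V}$.

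Refine this family and this subfamily by a labelled pair $(\fU,\fU')$, such that $|\fU|\subset\Omega_0$ and $|\fU'|\subset\Omega_0'$, with equality on $X_{\overline V}$. Put $M_0=M(\fU,\fU')$, and let $\mu$ be the refinement map.

The map $\mu$ factors through the restriction from the finite family $(U^1_\alpha)$ to $(U^0_\alpha)$. The complexes $\cE_I$ and $\cP$ are bounded above. So in each degree this restriction is a finite sum of restrictions to relatively compact open subsets.
\end{proof}

\subsection{The truncated direct images}\label{s:finite}
We treat both parts of Theorem \ref{thm:main} together. For $\sigma=(a,b)\in(a_*,a_\#)\times(b_\#,b_*)$, put
\[
H_\sigma(Q)=
\begin{cases}
H^k(X_a^b;Q)&\text{in case 1)},\\
H^k(X,X\setminus K_a^b;Q)&\text{in case 2)}.
\end{cases}
\]
For $\sigma'=(a',b')$, write $\sigma\prec\sigma'$ if $[a',b']\subset(a,b)$ in case 1), and if $[a,b]\subset(a',b')$ in case 2). There is then a natural map
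\begin{equation}\label{eq:tr}
H_\sigma(Q)\to H_{\sigma'}(Q).
\end{equation}

\begin{prop}\label{prop:onto}
For every module $Q$, the map \eqref{eq:tr} is surjective, and its kernel lies in the closure of $\{0\}$.
\end{prop}
\begin{proof}
In case 1), first replace $b$ by $b'$. By excision, the adjacent terms of the long exact sequence are the groups $H^j(\{\varphi<b\},\{\varphi<b'\};Q)$, $j=k,k+1$. Since $k\ge p+c$, Proposition \ref{prop:convex} shows that this first map is surjective, with kernel in the closure of $\{0\}$. Next replace $a$ by $a'$. Since $k+1\le\rho-q$, this second map is bijective by Proposition \ref{prop:concave}.

In case 2), we use the same propositions with $p$ and $q$ exchanged. First replace $a$ by $a'$. The adjacent terms are $H^j(\{\varphi<a\},\{\varphi<a'\};Q)$, $j=k-1,k$, and $k-1\ge q+c$. So this map is surjective, with kernel in the closure of $\{0\}$. Next replace $b$ by $b'$. The adjacent terms are $H^j(\{\varphi>b\},\{\varphi>b'\};Q)$, $j=k-1,k$. They vanish because $k\le\rho-p$.
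\end{proof}

Proposition \ref{prop:shrink} applies to \eqref{eq:tr}. In case 2), we first use excision to replace the target pair by $(\Omega_0,\Omega_0\setminus K_{a'}^{b'})$, where $\Omega_0=X_{a''}^{b''}$ with $a_*<a''<a'$ and $b'<b''<b_*$. Together with Proposition \ref{prop:onto}, this shows that the hypotheses of Theorem \ref{thm:crit} hold for every map \eqref{eq:tr}.

\begin{prop}\label{prop:bij}
If $Q=\cM(V')$, where $V'\Subset V$ is a Stein open set, then \eqref{eq:tr} is bijective.
\end{prop}
\begin{proof}
Let $\xi$ be in the kernel. Choose $\sigma_0\prec\sigma$, and lift $\xi$ to $\xi_0\in H_{\sigma_0}(Q)$. By Proposition \ref{prop:onto} for $\sigma_0\prec\sigma'$, the class $\xi_0$ lies in the closure of $\{0\}$. By Theorem \ref{thm:crit} b) for $\sigma_0\prec\sigma$, we get $\xi=0$.
\end{proof}

Let $\cH_\sigma(\cM)$ be the sheaf on $V$ associated with $V'\mapsto H_\sigma(\cM(V'))$. By Proposition \ref{prop:cech}, it is $R^k(f_{|X_a^b})_*\cF_\cM$ in case 1), and $R^kf_*R\Gamma_{K_a^b}\cF_\cM$ in case 2).

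By Proposition \ref{prop:bij}, $\cH_\sigma(\cM)\to\cH_{\sigma'}(\cM)$ is an isomorphism. So the first arrow in Theorem \ref{thm:crit} a) is injective as well as surjective. Near each point of $V$, we obtain functorial isomorphisms
\begin{equation}\label{eq:fin}
\cH_\sigma(\cM)\simeq\cH^k(\cL\otimes\cM).
\end{equation}

\subsection{End of the proof}\label{s:limit}
A closed subset of $X$ that is proper over $S$ lies, locally on $S$, in some $K_a^b$. In case 2), we therefore have $R^kf_!\cF_\cM=\varinjlim_\sigma\cH_\sigma(\cM)$ on $V$. The transition maps are isomorphisms, so \eqref{eq:fin} proves Theorem \ref{thm:main} 2).

Consider case 1), and let $Q$ be as in Proposition \ref{prop:bij}. By Proposition \ref{prop:concave} and excision, for each $b\in(b_\#,b_*]$ the group $H^k(X_a^b;Q)$ does not depend on $a\in[a_*,a_\#)$. By Proposition \ref{prop:bij}, it does not depend on $b\in(b_\#,b_*)$ either. It remains to reach $b=b_*$.

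Fix $a\in(a_*,a_\#)$ and a sequence $b_l\uparrow b_*$ in $(b_\#,b_*)$. Put $\Omega_l=X_a^{b_l}$ and $C_l=M(\fB(\Omega_l))\ot Q$. The maps $C_{l+1}\to C_l$ are surjective, and $\varprojlim C_l=M(\fB(X_a^{b_*}))\ot Q$. So we have an exact sequence
\begin{equation}\label{eq:ML}
0\to{\varprojlim}^1H^{k-1}(C_l)\to H^k(X_a^{b_*};Q)\to\varprojlim H^k(C_l)\to0 .
\end{equation}

Since $H^k(C_{l+1})\to H^k(C_l)$ is injective, the connecting map
\[
H^{k-1}(C_l)\to H^k(\Omega_{l+1},\Omega_l;Q)
\]
is surjective, hence open. By Proposition \ref{prop:convex}, $\{0\}$ is dense in its target. So its kernel, which is the image of $H^{k-1}(C_{l+1})$, is dense.

Coboundaries of $C_l$ lift to coboundaries of $C_{l+1}$. Thus the $(k-1)$-cocycles of $C_{l+1}$ have dense image in those of $C_l$. These are Fr\'echet spaces, so their ${\varprojlim}^1$ vanishes by the Mittag-Leffler theorem. The first term of \eqref{eq:ML} is a quotient of it, and vanishes too.

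We have shown that $H^k(X;Q)\to H^k(X_a^b;Q)$ is bijective for all $a_*\le a<a_\#$ and $b_\#<b\le b_*$. Passing to the associated sheaves on $V$ gives the assertion on restriction. Together with \eqref{eq:fin}, it gives \eqref{eq:bc}. This proves Theorem \ref{thm:main}. \qed

\end{document}
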